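\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

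\begin{document}

\title[An exact formula for Stark-Heegner points]{On an exact formula for Stark-Heegner points over genus fields of real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Stark-Heegner point attached to a quadratic ring class character of a real quadratic field is an explicit rational multiple of a Heegner point on $X_0(N)$. This makes the rationality theorem of Bertolini-Darmon and Mok exact, and the sign hypothesis of that theorem is not needed. We deduce a Gross-Zagier formula for these points, a bound for their denominators that is uniform over all genus characters, and a Gross-Kohnen-Zagier theorem.
\end{abstract}

\maketitle

\section{Introduction}

Fix an elliptic curve $E/\Q$ of conductor $N=pM$, where $p$ is an odd prime not dividing $M$. Write $f$ for its newform, $a_\ell$ for the Hecke eigenvalues of $f$, and $w_M,w_N$ for its Atkin-Lehner eigenvalues. Let $\overline{c}_p$ be the valuation at $p$ of the minimal discriminant of $E$.

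Let $\chi_1,\chi_2$ be the Dirichlet characters of two fundamental discriminants $D_1,D_2$ prime to $N$ (we count $1$ as fundamental). Put $D=D_1D_2$. Suppose that $K=\Q(\sqrt D)$ is a real quadratic field and that:
\begin{itemize}
\item $p$ is inert in $K$;
\item every prime factor of $M$ is split in $K$.
\end{itemize}
The pair $(\chi_1,\chi_2)$ gives a character $\chi$ of the narrow class group of the order of discriminant $D$. It is a {\it genus character} when $D_1$ and $D_2$ are coprime. Put $w=\chi_1(-1)=\chi_2(-1)$. In the factorization
\[
L(s,E/K,\chi)=L(s,E,\chi_1)\,L(s,E,\chi_2)
\]
the two factors have opposite signs, and we number them so that $L(s,E,\chi_2)$ has sign $-1$.

Darmon [D] attached to these data a point $P_\chi\in E(K_p)\otimes\Q$, the $\chi$-weighted sum of the Stark-Heegner points of discriminant $D$. It is built by $p$-adic integration from the modular symbol of $f$ of sign $w$, divided by a period $\Omega^w>0$ that makes this symbol rational. The periods are fixed once and for all. Darmon conjectured that $P_\chi$ is a global point and that it behaves like a Heegner point. The following was proved by Bertolini-Darmon [BD1] when $E$ has a second prime of multiplicative reduction, and by Mok [M] in general.

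\begin{theorem}[{[BD1], [M]}]\label{known}
Suppose that $\chi$ is a genus character and that $\chi_1(-M)=-w_M$. Then $P_\chi=t\cdot\mathbf{P}_\chi$ for some $t\in\Q^\times$ and some $\mathbf{P}_\chi\in(E(\Q(\sqrt{D_1},\sqrt{D_2}))\otimes\Q)^\chi$. It is non-zero if and only if $L'(1,E/K,\chi)\neq0$.
\end{theorem}

Longo-Vigni [LV] extended the method to Shimura curves, and Longo-Martin-Hu [LMH] to orders of odd conductor. All these proofs go through Hida families. They see only the point $P_\chi+a_p\operatorname{Frob}_pP_\chi$, which is zero when $\chi_1(-M)=w_M$. (This restriction is not displayed in the main theorem of the arXiv version of [LMH]; see the introduction of [DRo] for the precise statement.) Moreover, Theorem \ref{known} does not determine the position of $P_\chi$ in the Mordell-Weil group, nor how it varies with $K$. Our main theorem does both, with no condition on $\chi_1(-M)$.

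We denote by $\height$ the N\'eron-Tate height relative to a quadratic field, that is, twice the height occurring in the Birch and Swinnerton-Dyer conjecture over $\Q$. In part (iii), $P(D_1,D_2,r)$ is the extension of $P_\chi$ to arbitrary discriminants $D_1$ that is defined in \eqref{defP}.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] For every $\chi$ as above, $P_\chi$ belongs to $(E(\Q(\sqrt{D_2}))\otimes\Q)^{\chi_2}$, and
\[
L'(1,E/K,\chi)=\frac{\overline{c}_p\,(\Omega^w)^2}{\sqrt D}\,\height(P_\chi).
\]
\item[(ii)] There is an integer $t_E\geq1$, independent of $K$ and $\chi$, such that $t_EP_\chi$ lies in the image of $E(\Q(\sqrt{D_2}))$ for every genus character $\chi$.
\item[(iii)] Fix $D_2$. There is a point $\mathbf Y\in(E(\Q(\sqrt{D_2}))\otimes\Q)^{\chi_2}$, non-zero if and only if $L'(1,E,\chi_2)\ne0$, with the following property. Let $r\in\Z/2M\Z$, and let $\varrho\in\F_{p^2}$ have trace zero. Let $D_1$ run over all discriminants of sign $w$ such that
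\[
p^2\nmid D_1,\qquad D_1D_2\equiv r^2\bmod 4M,\qquad D_1D_2\equiv\varrho^2\bmod p,
\]
and embed each field $\Q(\sqrt{D_1D_2})$ in $\C_p$ so that $\sqrt{D_1D_2}$ reduces to $\varrho$. Then
\[
\sum_{D_1}P(D_1,D_2,r)\,e^{2\pi i|D_1|z}=\Theta_{r,\varrho}(z)\cdot\mathbf Y,
\]
where $\Theta_{r,\varrho}$ is a holomorphic modular form of weight $3/2$ on a congruence subgroup, with integer coefficients.
\end{enumerate}
\end{theorem}

All three parts come from one identity (Theorem \ref{product}):
\[
\overline{c}_p\cdot\mathcal L(D_3)\cdot P_\chi=2w\cdot g\cdot\by .
\]
Here $D_3$ is an auxiliary discriminant and $\mathcal L(D_3)$ is the algebraic part of $L(1,E,\chi_3)$. The number $g$ is a period of $f$ over Gross points of discriminant $D_1D_3$, and $\by$ is a twisted Heegner point of discriminant $D_2D_3$. For the trivial character we obtain the following.

\begin{corollary}\label{bsd}
Suppose that $L'(1,E/K)\neq0$, and let $\Omega^+$ be the volume of $E(\R)$ for a N\'eron differential. For $\chi=1$ write $P_\chi=\nu P_0$, where $P_0$ generates $E(K)$ modulo torsion and $\nu\in\Q$. Then the order of the Shafarevich-Tate group of $E/K$ predicted by the Birch and Swinnerton-Dyer conjecture equals
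\[
\Big(\nu\cdot\#E(K)_{\rm tors}\Big/\prod_{\ell\mid M}c_\ell\Big)^2,
\]
where the $c_\ell$ are the Tamagawa numbers of $E/\Q$.
\end{corollary}

A height formula of the type (i) is part of the conjectures of [D]. Darmon-Tornar\'ia [DT] proved a formula of Gross-Kohnen-Zagier type in a range accessible to Hida families, and conjectured it beyond that range. We prove nothing about characters of order greater than two; for these, see [DRo] for results on Selmer groups.

\bigskip

Our proof does not use Hida families. We express the two sides of the identity as $p$-adic limits of logarithms of elements $\bb_n$ and $\ba_n$ of $K$. The first is a product over intersection points of geodesics, and the second is the value of a modular function on a Heegner divisor. We show that $\ba_n^2\bb_n$ is a unit outside a fixed set of primes, and we control this unit by congruences at auxiliary primes.

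Several ingredients have well-known sources. The factorization of $\ba_n$ follows the method of Gross-Zagier [GZ1] and Gross-Kohnen-Zagier [GKZ], keeping track of the primes of $K$ as in Howard-Yang [HY]. That intersections of closed geodesics with the winding element produce the divisor sums of [GZ1] is an observation of Darmon-Pozzi-Vonk [DPV]. The use of tame primes to recover a $p$-adic invariant, and not only its norm, is in the spirit of Dasgupta-Kakde [DK].

In section 2 we give the definitions, state the identity, and deduce Theorem \ref{main} from it. Section 3 studies $\ba_n$ and $\bb_n$. Section 4 proves the congruences and concludes.

\section*{Notations}

We regard $\overline\Q$ as a subfield of $\C$ and fix an embedding $\overline\Q\hookrightarrow\C_p$. We fix a Tate uniformization $\Phi:\C_p^\times/q_E^\Z\to E(\C_p)$. The $p$-adic logarithm is normalized by $\log q_E=0$, and $\log_E=\log\circ\,\Phi^{-1}$ identifies $E(\overline\Q_p)\otimes\Q$ with $\overline\Q_p$. We put $\Gamma=\Gamma_0(M)/\{\pm1\}$. The Hilbert symbol is $(\cdot,\cdot)_\ell$.

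A discriminant is a non-zero integer congruent to $0$ or $1$ modulo $4$, and $[a,b,c]$ is the form $aX^2+bXY+cY^2$. Let $D_j$ be fundamental, with character $\chi_j$, and let $Q$ be an integral form whose discriminant is $D_j$ times a discriminant. As in [GKZ, I.2] we put
\[
\chi_j(Q)=\chi_j(k)=\prod_{\ell\mid D_j}(D_j,k)_\ell ,
\]
where $k$ is any value of $Q$ prime to $D_j$, and $\chi_j(Q)=0$ if there is none. The factor at $\ell$ can be computed from any $\ell$-adic unit represented by $Q$. We call it the local symbol of $Q$, and set it equal to $0$ if $\ell\mid Q$.

\section{R\'esum\'e on Stark-Heegner points and Heegner divisors}

Fix a modular parametrization $h:X_0(N)\to E$ with $h(\infty)=0$, and put
\[
V=\frac{4\pi^2}{\deg h}\int_{\Gamma_0(N)\backslash\mathcal H}|f|^2\,dx\,dy .
\]
This is the covolume of the period lattice of the differential on $E$ that pulls back to $2\pi if(z)\,dz$. Define modular symbols $I^\pm$ with rational values by
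\[
2\pi i\int_\rho^{\rho'}f(z)\,dz=\Omega^+I^+\{\rho\to\rho'\}+i\,\Omega^-I^-\{\rho\to\rho'\}.
\]
Only $\Omega^w$ enters into $P_\chi$, so we may and do assume that $\Omega^+\Omega^-=V$.

From now on we work with the following more general data.
\begin{itemize}
\item A fundamental discriminant $D_2$ of sign $w$, prime to $N$, with $\chi_2(-N)=w_N$. Thus $L(s,E,\chi_2)$ has sign $-1$.
\item An odd fundamental discriminant $D_3$ of sign $-w$, with $\chi_3(\ell)=\chi_2(\ell)$ for all $\ell\mid N$. Thus $L(s,E,\chi_3)$ has sign $+1$.
\item Any discriminant $D_1$ of sign $w$ such that $\gcd(D_1,D_2,D_3)=1$ and $D=D_1D_2$ is not a square in $\Q_p$.
\item Integers $r_1,r_2,r$ such that $r_j^2\equiv D_jD_3\bmod 4M$ and $D_3r\equiv r_1r_2\bmod 2M$.
\end{itemize}
Then $r^2\equiv D\bmod 4M$. Conversely, given $D_1$ and $r_2$, every $r$ with this property comes from a unique $r_1$ modulo $2M$. We put $K=\Q(\sqrt D)$, $\Delta_j=D_jD_3<0$, and $K_j=\Q(\delta_j)$ for $j=1,2$, where
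\[
\delta_1=i\sqrt{|\Delta_1|},\qquad\delta_2=\sgn(D_3)\,i\sqrt{|\Delta_2|},\qquad\text{so that }\ \delta_1\delta_2=-D_3\sqrt D .
\]
All primes dividing $N$ split in $K_2$, while $p$ does not split in $K_1$. Finally put
\[
\mathcal L(D_3)=\sum_{k\bmod|D_3|}\chi_3(k)\,I^{-w}\{k/|D_3|\to\infty\}\in\Q .
\]
The same sum for $I^w$ vanishes, and Birch's formula gives
\begin{equation}\label{birch}
\big(\Omega^{-w}\mathcal L(D_3)\big)^2=|D_3|\,L(1,E,\chi_3)^2 .
\end{equation}

\bigskip

We recall the construction of Stark-Heegner points from [BD1, section 1]. Let $\Gamma^{(p)}$ be the group of matrices in $\mathrm{SL}_2(\Z[1/p])$ that are upper triangular modulo $M$. There is a unique $\Gamma^{(p)}$-equivariant modular symbol $\mu$, valued in measures of total mass zero on $\PP(\Q_p)$, with $\mu\{\rho\to\rho'\}(\Z_p)=I^w\{\rho\to\rho'\}$. There is a unique $\Gamma^{(p)}$-invariant function $\int^\tau\!\int_\rho^{\rho'}\omega_f\in\C_p$ of $\tau\in\C_p\setminus\Q_p$ and of two cusps, additive in the path $\{\rho\to\rho'\}$, such that
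\begin{equation}\label{indef}
\int^{\tau_2}\!\!\int_\rho^{\rho'}\omega_f-\int^{\tau_1}\!\!\int_\rho^{\rho'}\omega_f=\int_{\PP(\Q_p)}\log\frac{z-\tau_2}{z-\tau_1}\,d\mu\{\rho\to\rho'\}(z).
\end{equation}
By uniqueness, this function is Galois equivariant, and $T_\ell$ acts on it by $a_\ell$ for $\ell\nmid N$.

For $\tau\in K\setminus\Q$, let $\gamma_\tau$ be the generator of the stabilizer of $\tau$ in $\Gamma$ whose eigenvalue on the column $(\tau,1)$ is $\pm\epsilon_\tau$ with $\epsilon_\tau>1$. Put $J_\tau=\int^\tau\!\int_\infty^{\gamma_\tau\infty}\omega_f$. There is a unique rational form $Q_\tau=[a,b,c]$ of discriminant $D$ with $\tau=(-b+\sqrt D)/2a$. Define a $\Gamma$-invariant function by
\[
\cc_0(\tau)=\begin{cases}\chi_2(Q_\tau)&\text{if $Q_\tau$ is integral, $M\mid a$ and $b\equiv r\bmod 2M$,}\\0&\text{otherwise.}\end{cases}
\]
The point $P=P(D_1,D_2,r)\in E(\overline\Q_p)\otimes\Q$ is defined by
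\begin{equation}\label{defP}
\log_EP=\sum_{\tau\bmod\Gamma}\cc_0(\tau)\,J_\tau .
\end{equation}
In the setting of the Introduction only primitive forms contribute, their classes form a torsor under the narrow class group, and $P=P_\chi$. (The usual definition of $P_\chi$ depends on $r$ and on a base point of the torsor, which affect only its sign.)

\bigskip

Next we define twisted Heegner divisors on $X_0(M)$. For $j=1,2$ consider the triples $(A,C,s)$, where $A$ is a complex elliptic curve, $C$ is a cyclic subgroup of order $M$, $s\in\End(A)$ acts on the Lie algebra by $\delta_j$, and $(s-r_j)/2$ is an endomorphism that kills $C$. The intersection pairing gives an integral form $v\mapsto\frac12(v\cdot sv)$ of discriminant $\Delta_j$ on $H_1(A,\Z)$. Let $\chi_3(s)$ be the value of $\chi_3$ on this form, and put
\[
Z_j=\sum_{(A,C,s)}\frac{\chi_3(s)}{\#(\operatorname{Aut}(A,C)/\pm1)}\,(A,C).
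\]
The divisor $6Z_j$ is integral. The weight $\chi_3(s)$ can be read off from the Weil pairing on $A[D_3]$. It is therefore multiplied by $\chi_3(\sigma)$ under $\sigma\in\Gal(\overline\Q/\Q)$, by $\chi_3(-1)$ under $s\mapsto-s$, and by $\chi_3(d)$ under an isogeny of degree $d$ prime to $D_3$. Hence
\begin{equation}\label{galois}
\sigma Z_j=\begin{cases}\chi_3(\sigma)\,Z_j&\text{if }\sigma\delta_j=\delta_j,\\ \chi_3(\sigma)\chi_3(-M)\,W_MZ_j&\text{otherwise,}\end{cases}
\end{equation}
where $W_M$ is the Atkin-Lehner involution.

Let $\mathcal X$ be the ordinary locus of $X_0(M)$, cusps included, as an affine $p$-adic formal scheme over $W(\overline\F_p)$. The canonical subgroup identifies $\mathcal X$ with the component containing $\infty$ of the smooth locus of the Deligne-Rapoport model [DRa] of $X_0(N)$. Thus $h$ is defined on $\mathcal X$. So is the correspondence $U_p$, which sums the quotients by the $p$ non-canonical subgroups of order $p$. The points of $Z_2$ lie in $\mathcal X$, and their lifts form a twisted Heegner divisor on $X_0(N)$. Put
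\[
\by=h(Z_2)\in E(\Q(\sqrt{D_2},\sqrt{D_3}))\otimes\Q .
\]
Since $\chi_3(-N)w_N=-1$, formula \eqref{galois} at level $N$ shows that $\Gal(\overline\Q/\Q)$ acts on $\by$ through $\chi_2$. Taking a trace, we see that $12\by$ comes from $E(\Q(\sqrt{D_2}))$.

By the N\'eron mapping property, $h$ maps $\mathcal X$ into the $p$-adic completion of the identity component of the N\'eron model of $E$. Hence $h=\Phi\circ u_E$ on $\mathcal X$, for a unit $u_E\in\mathcal O(\mathcal X)^\times$. Let
\[
\xi=\sum_i\xi_i\,(A_i,C_i)
\]
be the divisor of the reduction of $u_E$ modulo $p$; here $(A_i,C_i)$ runs over the supersingular points of $X_0(M)$. Let $\langle\cdot,\cdot\rangle$ be the pairing for which these points are orthogonal, with norms $e_i=\#(\operatorname{Aut}(A_i,C_i)/\pm1)$. By Eichler's theory the $T_\ell$ are self-adjoint for this pairing, their eigenvalues occur in $M_2(\Gamma_0(N))$, and those of $f$ occur exactly once. The next lemma is well known, {\it cf.} [Tak].

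\begin{lemma}\label{degree}
The divisor $\xi$ spans the $f$-eigenspace, and $\langle\xi,\xi\rangle=\overline c_p\deg h$.
\end{lemma}
\begin{proof}
Since $h\circ T_\ell-a_\ell h$ is constant, $T_\ell\xi=a_\ell\xi$. The points of $X_0(N)$ reducing to $(A_i,C_i)$ form an open annulus of width $e_i$. On it $h$ lifts to a unit, whose valuation is a linear function of slope $\pm\xi_i$. On each of the two ordinary components the valuation of a lift is constant. So the $i$-th annulus covers, with degree $|\xi_i|$, a path of length $e_i|\xi_i|$ in the circle $\R/\overline c_p\Z$ of valuations on the Tate curve. Integrating the degree of $h$ over this circle gives $\sum e_i\xi_i^2=\overline c_p\deg h$.
\end{proof}

The reduction $\red Z_1$ of $Z_1$ modulo $p$ is supersingular. Put $g=\langle\xi,\red Z_1\rangle$. We can now state the identity, whose proof occupies sections 3 and 4.

\begin{theorem}\label{product}
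For all data as above, the following holds in $E(\overline\Q_p)\otimes\Q$:
\[
\overline c_p\cdot\mathcal L(D_3)\cdot P(D_1,D_2,r)=2w\cdot g\cdot\by .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, admitting Theorem \ref{product}]
The conditions on $D_3$ force the sign $+1$. By Friedberg-Hoffstein [FH] we may therefore choose $D_3$, prime to any given integer, with $\mathcal L(D_3)\neq0$.

(i) Take $D_3$ prime to $D$. The first assertion is then immediate. The divisors $\red Z_1$ and $Z_2$ are sums over one class group orbit of Gross points and of Heegner points, weighted by the genus characters $(\chi_1,\chi_3)$ and $(\chi_2,\chi_3)$ and divided by half the number of units. The formulas of Gross and of Gross-Zagier, in the form of [CST, Theorems 1.2 and 1.1], thus read
\begin{align}
L(1,E,\chi_1)L(1,E,\chi_3)&=\frac{2V\deg h}{\sqrt{|\Delta_1|}}\cdot\frac{g^2}{\langle\xi,\xi\rangle},\notag\\
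L'(1,E,\chi_2)L(1,E,\chi_3)&=\frac{2V}{\sqrt{|\Delta_2|}}\,\height(\by).\label{gz}
\end{align}
Multiply them, and apply Lemma \ref{degree} and Theorem \ref{product}:
\[
L'(1,E/K,\chi)\,L(1,E,\chi_3)^2=\frac{V^2\height(2g\by)}{\overline c_p|D_3|\sqrt D}=\frac{\overline c_pV^2\mathcal L(D_3)^2}{|D_3|\sqrt D}\,\height(P_\chi).
\]
Now use $V=\Omega^w\Omega^{-w}$ and \eqref{birch}.

(ii) When $D_1$ and $D_2$ are coprime, the conditions on $D_3$ depend only on $w$ and on the values $\chi_2(\ell)$ for $\ell\mid N$. So finitely many $D_3$ with $\mathcal L(D_3)\ne0$ suffice for all genus characters. Since $6g\in\Z$ and $12\by$ comes from $E(\Q(\sqrt{D_2}))$, the assertion follows.

(iii) Take $D_3$ prime to $D_2$, fix $r_2$, and put $\mathbf Y=2w\by/(\overline c_p\mathcal L(D_3))$. The criterion for $\mathbf Y\neq0$ is \eqref{gz}. For $\varrho'\in\F_{p^2}$ put
\[
g(D_1,r_1,\varrho')=\sum_i\xi_i\sum_s\chi_3(s)\in\Z .
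\]
Here $s\in\End(A_i)$ runs over the elements with $s^2=\Delta_1$ that act on the Lie algebra by $\varrho'$ and for which $(s-r_1)/2$ is an endomorphism killing $C_i$. The weight $\chi_3(s)$ is defined by the Weil pairing, using the reduction of $e^{2\pi i/|D_3|}$. As $p^2\nmid\Delta_1$, Deuring's lifting theorem gives $g=g(D_1,r_1,\varrho')$, where $\varrho'$ is the residue of $\delta_1=-D_3\sqrt D/\delta_2$. Hence
\[
P(D_1,D_2,r)=g(D_1,r_1,-D_3\varrho/\delta_2)\,\mathbf Y
\]
for the fixed embedding of $K$, if $\sqrt D$ reduces to $\varrho$ under it.

The same formula holds for the other embedding of $K$, which replaces $\log_EP$ by its conjugate. If $p\mid D$, then $\log_EP$ lies in $K_p\cap\Q_{p^2}=\Q_p$ and nothing changes. If $p\nmid D$, Frobenius multiplies $\log_E\mathbf Y$ by $a_p\chi_2(p)$. It also multiplies $\xi$ by $a_p$ and the weights by $\chi_3(p)=\chi_2(p)$, so $g(D_1,r_1,-\varrho')=a_p\chi_2(p)\,g(D_1,r_1,\varrho')$, as required.

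Finally let $D_1$ vary, and sum over the classes $r_1$ compatible with $r$. Then $s$ runs over the definite ternary lattice of trace zero elements of $\End(A_i)$, subject to congruence conditions and with a periodic weight, and $|D_1|=\deg(s)/|D_3|$. So the generating series of these integers is a linear combination of ternary theta series, which has weight $3/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bsd}]
The group $E(K)$ has rank one by Gross-Zagier and Kolyvagin. A minimal model of $E/\Q$ stays minimal over $K$, and the product of the Tamagawa numbers of $E/K$ is $\overline c_p\prod_{\ell\mid M}c_\ell^2$. So the predicted order is the quotient of $L'(1,E/K)$ by
\[
\frac{(\Omega^+)^2}{\sqrt D}\cdot\frac{\height(P_0)\,\overline c_p\prod_{\ell\mid M}c_\ell^2}{(\#E(K)_{\rm tors})^2}.
\]
Now apply Theorem \ref{main}(i).
\end{proof}

\section{Certain algebraic numbers}

Let $S$ be the set of primes dividing $NDD_3$, and put $K'=\Q(\sqrt{D_1},\sqrt{D_2},\sqrt{D_3})$. Call an odd prime $\ell\notin S$ {\it auxiliary} if $\chi_2(\ell)=\chi_3(\ell)=1$.

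Suppose that an eigenform in $M_2(\Gamma_0(N))$ has the eigenvalues of $f$ at all auxiliary primes. Since $E$ has no complex multiplication, Chebotarev's theorem shows that its Galois representation is the twist of that of $f$ by a character of $\Q(\sqrt{D_2},\sqrt{D_3})$. This character has conductor prime to $N$, so it is trivial. Hence some integral polynomial $t_0$ in the $T_\ell$, $\ell$ auxiliary, acts on $M_2(\Gamma_0(N))$ as a non-zero multiple of the projector onto $f$. Fix $t=6t_0^2$. Then:
\begin{itemize}
\item $t$ has degree zero, since $t_0$ kills the Eisenstein series of level $p$;
\item $t$ kills $H_1(\Gamma,\Z)$ and $H^1(\Gamma,\Z)$;
\item $tZ_1$ is the divisor of a function $u\in K'(X_0(M))^\times$, since $6t_0Z_1$ has degree zero and $t_0$ kills $J_0(M)$.
\end{itemize}
Let $\mathcal Q$ be a finite set of auxiliary primes that split in $K$ and do not occur in $t$. It will be chosen in section 4. Put
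\[
t_{\mathcal Q}=\prod_{q\in\mathcal Q}(T_q-2),\qquad T=t\cdot t_{\mathcal Q},
\]
and let $T(f)$ be the eigenvalue of $T$ on $f$. Throughout, $n$ is a positive {\bf even} integer.

\bigskip

The first number is
\[
\ba_n=u\big(t\,t_{\mathcal Q}^2\,U_p^nZ_2\big).
\]
The divisor on which $u$ is evaluated is integral of degree zero. It is disjoint from $tZ_1$ because $K_1\neq K_2$. We have $U_p^nZ_2=(T_{p^n}-\chi_3(p)T_{p^{n-1}})Z_2$ on $X_0(M)$. By \eqref{galois}, each element of $\Gal(\overline\Q/K)$ therefore acts on both divisors by the same operator $\pm1$ or $\pm W_M$. Hence $\ba_n\in K^\times$.

\begin{proposition}\label{lima}
We have $\displaystyle\lim_{n\to\infty}\log\ba_n=T(f)^2\,\frac{g}{\overline c_p\deg h}\,\log_E\by$.
\end{proposition}
\begin{proof}
Extend scalars to a finite extension of $W(\overline\F_p)$, with uniformizer $\varpi$, over which $u$ is defined. After scaling, $u$ is a unit on $\mathcal X$, and its reduction has divisor
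\[
t\red Z_1=\frac{t(f)\,g}{\langle\xi,\xi\rangle}\,\xi .
\]
Write this coefficient as $k'/k$ with $k,k'\in\Z$. Then $u^k=u_E^{k'}v$ up to a constant, with $v\in1+\varpi\mathcal O(\mathcal X)$.

The function $v\circ U_p$ is the norm of $v$ along the quotient by the canonical subgroup. This is a finite flat map $\mathcal X\to\mathcal X$ of degree $p$ lifting Frobenius [Ka, Chapter 3], so its trace is divisible by $p$. The norm thus maps $1+\varpi^j\mathcal O(\mathcal X)$ into $1+\varpi^{j+1}\mathcal O(\mathcal X)$ for $j\geq1$, and $v\circ U_p^n$ tends to $1$.

On the other hand, $\log u_E(U_p^nZ)=a_p^n\log_Eh(Z)=\log_Eh(Z)$ for any divisor $Z$ of degree zero on $\mathcal X$. Take $Z=t\,t_{\mathcal Q}^2Z_2$ and use Lemma \ref{degree}.
\end{proof}

\bigskip

We turn to the second number. A $\Gamma$-invariant function on $K\setminus\Q$ supported on finitely many orbits is the same thing as a combination of oriented closed geodesics. A finitely supported function on $\Q/\Z$ is a combination of the vertical geodesics $\{\rho\to\infty\}$. On both kinds of functions the Hecke correspondences act by
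\[
(T_\ell\phi)(z)=\phi(\ell z)+\sum_{j\bmod\ell}\phi\Big(\frac{z+j}\ell\Big).
\]
Define $\ee_n(\rho)=\chi_3(|D_3|p^n\rho)$ if $|D_3|p^n\rho\in\Z$, and $\ee_n(\rho)=0$ otherwise. Define $\ee_0$ in the same way. Put
\[
\cc=T\cc_0,\qquad\ee=T\ee_n .
\]
Fix $z_0\in\mathcal H$ lying on no geodesic between cusps. For $\gamma\in\Gamma$ put
\[
\kappa_n(\gamma)=\sum_{\rho\in\Q\cap[0,1)}\ \sum_{\gamma'\in\Gamma}\ee(\rho)\,\big([z_0,\gamma z_0]\cdot\gamma'\{\rho\to\infty\}\big)\,(\gamma'\infty),
\]
where the dot is the oriented intersection number in $\mathcal H$. The sum is finite, and $\kappa_n$ is a $1$-cocycle with values in the divisors on $\PP(\Q)$.

Let $\mathcal F$ be the multiplicative group generated by $K^\times$ and the linear forms $F_\tau=X-\tau Y$ with $\tau\in K\setminus\Q$, taken modulo $\pm1$. We evaluate its elements at a cusp by using a primitive integral vector. With $\tau_0$ running over representatives of the $\Gamma$-orbits, define
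\[
\bb_n=\prod_{\tau_0}F_{\tau_0}\big(\kappa_n(\gamma_{\tau_0})\big)^{\cc(\tau_0)}\in K^\times/\pm1 .
\]

\begin{proposition}\label{limb}
We have $\displaystyle\lim_{n\to\infty}\log\bb_n=-w\,T(f)^2\,\frac{\mathcal L(D_3)}{\deg h}\,\log_EP$.
\end{proposition}
\begin{proof}
Consider the $1$-chain $\sum\cc(\tau_0)\,[\gamma_{\tau_0}]\otimes F_{\tau_0}$ of $\Gamma$ with coefficients in $\mathcal F$. Its boundary is $\prod\epsilon_{\tau_0}^{\cc(\tau_0)}$, up to inversion. This product is $1$, because $T_\ell$ multiplies the total length of a combination of closed geodesics by $\ell+1$, and $t$ has degree zero. So the chain is a cycle, and $\bb_n$ is its pairing with the class of $\kappa_n$.

The degree map $\mathcal F\to\Z$ sends this cycle to the class of $\cc$ in $H_1(\Gamma,\Z)$, which is zero. The cycle is therefore homologous to a cycle $\sum_j[\gamma_j]\otimes G_j$, independent of $n$, in which each $G_j$ has degree zero. Each $\log G_j$ is a continuous function on $\PP(\Q_p)$. By \eqref{indef} and the Hecke property,
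\begin{equation}\label{poisson}
\sum_j\int\log G_j\,d\mu\{\infty\to\gamma_j\infty\}=\sum_{\tau_0}\cc(\tau_0)J_{\tau_0}=T(f)\log_EP .
\end{equation}

The class of $T\ee_0$ in the homology of $X_0(N)$ relative to the cusps is $f$-isotypic. Its intersection number with the loop defined by $\gamma\in\Gamma_0(N)$ is thus $1/\deg h$ times the intersection number of the images on $E$. Two classes on $E$ with periods $z,z'$ have intersection number $\operatorname{Im}(\bar zz')/V$. As $V=\Omega^+\Omega^-$, we get
\[
\gamma\cdot T\ee_0=C\cdot I^w\{\infty\to\gamma\infty\},\qquad C=w\,T(f)\,\mathcal L(D_3)/\deg h .
\]

Now push $\kappa_n$ and $\mu$ forward to $\PP(\Z/p^{n+1})$, after clearing a denominator independent of $n$. By Shapiro's lemma, their classes in $H^1(\Gamma,\Z[\PP(\Z/p^{n+1})])$ are determined by the homomorphisms $\Gamma_0(Np^n)\to\Z$ that give the mass of the disc $\{|z|>p^n\}$ around $\infty$. For $\kappa_n$ this is the intersection number with $\ee$ on $X_0(Np^n)$. The map $X_0(Np^n)\to X_0(N)$, $z\mapsto p^nz$, has degree $p^n$, and it pulls $T\ee_0$ back to $\ee$. So we obtain $\gamma\mapsto C\cdot I^w\{\infty\to p^n\gamma\infty\}$. For $\mu$ we obtain $\gamma\mapsto-I^w\{\infty\to p^n\gamma\infty\}$, because $z\mapsto p^nz$ belongs to $\Gamma^{(p)}$ and carries the disc to the complement of $\Z_p$.

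Thus $\kappa_n$ and $-C\mu$ are cohomologous at level $p^{n+1}$. Modulo any given power of $p$, the functions $\log G_j$ factor through $\PP(\Z/p^{n+1})$ for large $n$. Hence $\log\bb_n$ tends to $-C$ times \eqref{poisson}.
\end{proof}

It remains to show that $\log(\ba_n^2\bb_n)$ tends to zero. The rest of this section proves the following.

\begin{proposition}\label{unit}
The number $\ba_n^2\bb_n$ is a unit outside $S$.
\end{proposition}

We first rewrite $\bb_n$. Let $\iota(\tau,\rho)$ be the intersection number of the geodesic from the conjugate $\tau'$ to $\tau$ with $\{\rho\to\infty\}$. It is the sign of the first coefficient $a$ of $Q_\tau$ if $\rho$ lies between $\tau$ and $\tau'$, and $0$ otherwise. For a function $G$ of $(\tau,\rho)$ with values in an abelian group, put
\[
[G]=\sum_{(\tau,\rho)}\cc(\tau)\,\ee(\rho)\,\iota(\tau,\rho)\,G(\tau,\rho),
\]
where pairs are taken modulo simultaneous translation by $\Z$. Since $t$ kills $H^1(\Gamma,\Z)$ and $H_1(\Gamma,\Z)$,
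\begin{equation}\label{van1}
[G]=0\quad\text{if $G$ depends only on the orbit $\Gamma\tau$, or only on $\rho$.}
\end{equation}
For $\tau=\gamma'^{-1}\tau_0$ put $\alpha_\tau=F_{\tau_0}(\gamma'\infty)$. It is well defined up to $\pm\epsilon_{\tau_0}^\Z$. With $\Lambda_\tau=\Z+\Z\tau$, and $a_0$ the first coefficient of $Q_{\tau_0}$, we have
\begin{equation}\label{alpha}
\alpha_\tau\Lambda_\tau=\Lambda_{\tau_0},\qquad\mathcal N_{K/\Q}\,\alpha_\tau=a/a_0 .
\end{equation}
In the definition of $\bb_n$, collect the $\gamma'$ in one coset of $\langle\gamma_{\tau_0}\rangle$. Their intersection numbers add up to $\iota(\tau,\rho)$. So if $\lambda$ is a homomorphism on $K^\times/\pm1$ that kills $\epsilon_\tau$ whenever $\cc(\tau)\neq0$, then
\begin{equation}\label{lambda}
\lambda(\bb_n)=[\lambda(\alpha_\tau)].
\end{equation}

\bigskip

We now break these sums into local factors. Given $(\tau,\rho)$ with $Q_\tau=[a,b,c]$, put
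\[
\beta=a\rho,\qquad x=b+2\beta,\qquad m=\frac{D-x^2}4,\qquad\theta=\frac{\sqrt D-x}2 .
\]
Then $\tau=(\theta+\beta)/a$ and
\begin{equation}\label{form}
Q_\tau=[a,\ x-2\beta,\ (\beta^2-x\beta-m)/a].
\end{equation}
We have $\iota(\tau,\rho)\ne0$ exactly when $m>0$. The pair $(-\tau,-\rho)$ has the same $x$ and $\beta$, the opposite $a$, and the same value of $\cc\,\ee\,\iota$. For fixed $x$, the pairs with $a>0$ correspond to the choices of $a\in\Q_{>0}$ and $\beta\in\Q/a\Z$. These correspond to the homothety classes of lattices $\Z a+\Z(\theta+\beta)\subset K$, hence to families of vertices of the Bruhat-Tits trees,
\[
v_\ell=(i,\beta),\qquad i=\ord_\ell a,\quad\beta\in\Q_\ell/\ell^i\Z_\ell,
\]
almost all equal to $(0,0)$. The vertices with $\beta=0$ form an apartment, and the distance from $(i,\beta)$ to it is $\max(0,i-\ord_\ell\beta)$.

The product formula for the Hilbert symbol gives, for $a>0$ and $n$ even,
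\[
\cc_0(\tau)=\prod_\ell\cc_\ell(v_\ell),\qquad\ee_n(\rho)=\prod_\ell\ee_{n,\ell}(v_\ell),
\]
with the following local factors.
\begin{itemize}
\item $\cc_\ell$ vanishes unless the form \eqref{form} is integral at $\ell$ and satisfies the level conditions there. It is then $\chi_2(\ell)^i$ if $\ell\nmid D_2$. If $\ell\mid D_2$, it is $(D_2,a)_\ell$ times the local symbol of the form for $D_2$.
\item If $\ell\nmid D_3$, then $\ee_{n,\ell}=\chi_3(\ell)^i$ on the apartment (for $\ell=p$, within distance $n$ of it), and $0$ elsewhere. If $\ell\mid D_3$, then $\ee_{n,\ell}=(D_3,\beta)_\ell$ when $\ord_\ell\beta=i-1$, and $0$ otherwise.
\end{itemize}
The operator $T_\ell$ acts on the factor at $\ell$ as the adjacency operator of the tree. We expand both copies of $t$ into monomials. All the counts below are to be made for each pair of monomials and then added; we suppress this from the notation. Let $W_\ell(x)$ be the sum over the vertices of the product $\cc_\ell\,\ee_{n,\ell}$, after the Hecke operators at $\ell$ have been applied to the two factors.

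\bigskip

There are similar counts for Heegner divisors. Let $B_x$ be the quaternion algebra over $\Q$ generated by $s_1,s_2$ with
\[
s_j^2=\Delta_j,\qquad s_1s_2+s_2s_1=2D_3x .
\]
The element $s_3=s_1-(x/D_2)s_2$ anticommutes with $s_2$, and $s_3^2=4m\Delta_2/D_2^2$. So $B_x=(\Delta_2,-m)$, which is definite. Put $\theta_j=(s_j-r_j)/2$. If $B_x$ is ramified at $\ell$, put $W'_\ell(x)=0$. Otherwise let $\mathcal V_j$ be the set of vertices of its tree at $\ell$ whose lattices are preserved by $\theta_j$, and define $W_\ell'(x)$ as follows.
\begin{itemize}
\item For $\ell\mid M$, it is the number of vertices in $\mathcal V_1\cap\mathcal V_2$ together with a cyclic subgroup of order $\ell^{\ord_\ell M}$ of the lattice modulo $M$, killed by $\theta_1$ and $\theta_2$.
\item For $\ell=p$, it is the number of vertices of $\mathcal V_1$ within distance $n$ of $\mathcal V_2$.
\item For $\ell\mid D_3$, it is the sum over $\mathcal V_1\cap\mathcal V_2$ of the product of the local symbols, for $D_3$, of the two forms $v\mapsto\frac12\det(v,s_jv)$. This product does not depend on the basis of the lattice.
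\item For the other $\ell$, it is the sum over the vertices of the product of the characteristic functions of $\mathcal V_1$ and $\mathcal V_2$, after the Hecke operators at $\ell$, if any, have been applied. By self-adjointness it is immaterial how these operators are distributed between the two factors.
\end{itemize}

\begin{lemma}\label{match}
For every $x\in\Q$ with $x^2<D$ and every prime $\ell$, we have $W_\ell(x)=W'_\ell(x)$.
\end{lemma}
\begin{proof}
We write $\ord$ for $\ord_\ell$. The trace of $\theta_1\theta_2$ is $(D_3x+r_1r_2)/2$. So $\theta_1,\theta_2$ generate a $\Z_\ell$-order $R$ exactly when $D_3^2m\in\Z_\ell$, and $R$ then has reduced discriminant $D_3^2m$.

\smallskip
{\it Case 1: $\ell\nmid\Delta_2$ and $\ell$ splits in $K_2$.} This covers the primes dividing $N$ and the auxiliary primes. Let $s$ be multiplication by $\sqrt D$ on $K$, and let $s'$ be the linear map with $s'(1)=1$ and $s'(\theta)=-\theta$. In the basis $(a,\theta+\beta)$,
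\[
s=\begin{pmatrix}b&-2c\\2a&-b\end{pmatrix},\qquad s'=\begin{pmatrix}1&2\rho\\0&-1\end{pmatrix},\qquad ss'+s's=2x .
\]
Let $\delta\in\Z_\ell^\times$ be a square root of $\Delta_2$ congruent to $r_2$ modulo $2M\Z_\ell$. Then $s_1\mapsto D_3\delta^{-1}s$, $s_2\mapsto\delta s'$ splits $B_x$ at $\ell$. Under this splitting $\mathcal V_1$ is the set where \eqref{form} is integral, and $\mathcal V_2$ is the apartment $\beta=0$. If $\ell\mid M$, the subgroup killed by $\theta_2$ is generated by the first basis vector, and $\theta_1$ kills it exactly when $M\mid a$ and $b\equiv r\bmod 2M$ in $\Z_\ell$. Since $\chi_2(\ell)\chi_3(\ell)=1$, the two counts are the same.

\smallskip
{\it Case 2: $\ell\nmid\Delta_2$ and $\ell$ is inert in $K_2$.} Here $W_\ell=\sum_{i=0}^{\ord m}(-1)^i$. This is $1$ if $\ord m$ is even and non-negative, and $0$ otherwise. The algebra $B_x$ is split exactly when $\ord m$ is even. In that case $\mathcal V_2$ is a single vertex, which lies in $\mathcal V_1$ exactly when $R$ is an order.

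\smallskip
{\it Case 3: $\ell\mid D_2$ and $\ell\nmid D_3$.} Both sides are $0$ if $\ord m<0$. Both are $1$ if $\ord m=0$, since $R$ is then a maximal order in a split algebra. Suppose $\ord m>0$. Then $\ell\mid x$, so $[\ell^i,x,-m/\ell^i]$ is primitive only for $i=0$ and $i=\ord m$. This gives $W_\ell=1+(\Delta_2,-m)_\ell$.

If $B_x$ is split, $\mathcal V_2$ consists of two vertices, exchanged by a uniformizer of $K_2\otimes\Q_\ell$. The order $R$ preserves one of them, and its image in $M_2(\F_\ell)$ is a proper subalgebra. This subalgebra contains the uniformizer, a non-zero nilpotent, so it preserves the kernel of that nilpotent. Hence $R$ preserves the other vertex too, and $W'_\ell=2$.

\smallskip
{\it Case 4: $\ell\mid D_3$.} Then $\ell$ is odd, and $\ell\nmid D_j$ for some $j\in\{1,2\}$; take $j=2$ if possible. Put $\varepsilon=\leg{D_j}{\ell}$ and $\eta=(D_3,\cdot)_\ell$. We claim that $\cc_\ell=\varepsilon^i$ on integral forms. For $j=2$ this is the definition. For $j=1$ the form represents a unit $k$, and $ak$ is a norm from $K\otimes\Q_\ell$, so $(D_2,ak)_\ell=(D_1,ak)_\ell=\varepsilon^i$. Thus
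\[
W_\ell=\sum\varepsilon^i\eta(\beta),
\]
summed over $i\geq0$ and $\beta\bmod\ell^i$ with $\ord\beta=i-1$, $x-2\beta\in\Z_\ell$ and $\beta^2-x\beta-m\in\ell^i\Z_\ell$. Both counts are now symmetric in the indices $1,2$, so we may assume $j=2$.

If $\ord x<-1$, both sides vanish. If $\ord x=-1$, the only term is $i=0$, $\beta=x/2$, so $W_\ell=\eta(2x)$. In this case $R$ has unit discriminant, so there is exactly one vertex. In a suitable basis the two forms are congruent to $k_1X^2$ and $k_2Y^2$ modulo $\ell$, and $D_3x\equiv-2k_1k_2$. So $W'_\ell=\eta(-2D_3x)=\eta(2x)$.

Now let $x\in\Z_\ell$, so that $i\geq1$. We first compute $W_\ell'$ when $B_x$ is split. The set $\mathcal V_2$ has two vertices, at which $s_2$ has forms $[k_1,0,\ell k_2]$ and $[\ell k_1,0,k_2]$ with units $k_1,k_2$. At the first vertex, $D_2s_3$ has a form $[k_1y,\ell y',-\ell k_2y]$ with
\[
\ell^2y'^2-\Delta_2y^2=4m\Delta_2 .
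\]
The two terms on the left have valuations of different parity. So $y,y'\in\Z_\ell$, and $y^2\equiv x^2-D\bmod\ell$. The forms of $D_2s_1$ at the two vertices are therefore integral, and congruent to $k_1(x+y)X^2$ and $k_2(x-y)Y^2$. Hence
\begin{equation}\label{legendre}
W'_\ell=\varepsilon\left(\leg{x+y}\ell+\leg{x-y}\ell\right),\qquad(x+y)(x-y)\equiv D\bmod\ell .
\end{equation}
There are three possibilities.

(a) $\ell\mid D$. Then $\beta\equiv x/2\bmod\ell$. If $x$ is a unit, only $i=1$ occurs, and $W_\ell=\varepsilon\eta(2x)$. Also $-m$ is then a square, so $B_x$ is split, and \eqref{legendre} gives the same value. If $\ell\mid x$, then $W'_\ell=0$. In this case $i\geq2$, and the condition on $\beta^2-x\beta-m$ becomes $\ell^i\mid m$. The sum of $\eta(\beta)$ vanishes for each $i$, so $W_\ell=0$.

(b) $D$ is a non-residue. Then $\beta^2-x\beta-m$ has no root modulo $\ell$, and the two terms of \eqref{legendre} cancel. Both sides vanish.

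(c) $D$ is a non-zero residue. The roots $\beta_\pm=(x\pm\sqrt D)/2\in\Z_\ell$ are distinct modulo $\ell$. The terms of $W_\ell$ are $\beta=\beta_\pm$, $i=1+\ord\beta_\pm$, so
\[
W_\ell=\varepsilon\big((\Delta_2,\beta_+)_\ell+(\Delta_2,\beta_-)_\ell\big).
\]
As $\beta_+\beta_-=-m$, this vanishes when $B_x$ is ram&#8203;ified. Otherwise it equals $2\varepsilon\eta(\beta_+)$, where we choose the root $\beta_+$ to be a unit. This agrees with \eqref{legendre}, since
\[
4\beta_+(x\pm y)\equiv(x\pm y+\sqrt D)^2\bmod\ell .\qedhere
\]
\end{proof}

\begin{corollary}\label{van2}
Let $\ell\nmid\Delta_2$ be split in $K_2$. If $G(\tau,\rho)$ depends only on $x$ and on the vertex $v_\ell$, then $[G]=0$.
\end{corollary}
\begin{proof}
The definite algebra $B_x$ is ramified at some prime $\ell'$, and $\ell'\ne\ell$. The contribution of $x$ to $[G]$ has the factor $W_{\ell'}(x)=W'_{\ell'}(x)=0$.
\end{proof}

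\begin{proof}[Proof of Proposition \ref{unit}]
Let $\mathfrak l$ be a prime of $K$ above $\ell\notin S$, and extend it to $\overline\Q$. By \eqref{lambda}, \eqref{alpha} and \eqref{van1},
\begin{equation}\label{ordb}
\ord_{\mathfrak l}\bb_n=[-\ord_{\mathfrak l}(\mathcal O_K\Lambda_\tau)].
\end{equation}
The curve $X_0(M)$ is smooth at $\ell$ with irreducible fibre. So $\ord_{\mathfrak l}\ba_n$ is the intersection number at this place of the closures of $tZ_1$ and $t\,t_{\mathcal Q}^2U_p^nZ_2$.

Suppose that $\ell$ splits in $K_2$. Then \eqref{ordb} vanishes by Corollary \ref{van2}. The points of the second divisor reduce to ordinary curves with endomorphism algebra $K_2$, which does not contain $K_1$. So the two divisors do not meet, and $\ord_{\mathfrak l}\ba_n=0$.

Suppose now that $\ell$ is inert in $K_2$. Put
\[
k(x)=\ord_{\mathfrak l}\frac{x+\sqrt D}2,\qquad W^{(\ell)}(x)=\prod_{\ell'\neq\ell}W_{\ell'}(x).
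\]
The vertices at $\ell$ that contribute to \eqref{ordb} are $(i,0)$ with $0\le i\le\ord_\ell m$. They have weight $(-1)^i$, and $\mathcal O_K\Lambda_\tau$ is generated at $\mathfrak l$ by $1$ and $\theta/\ell^i$. If $k(x)>0$, then $\theta$ is a unit at $\mathfrak l$, $\ord_\ell m=k(x)$, and this ideal has valuation $-i$. If $k(x)=0$, it has valuation $0$. If $k(x)>0$ is even, then $B_x$ is split at $\ell$, hence ramified at another prime, and $W^{(\ell)}(x)=0$. For odd $k$ we have $\sum_{i=0}^k(-1)^ii=-(k+1)/2$. Counting both signs of $a$, we find
\begin{equation}\label{valb}
\ord_{\mathfrak l}\bb_n=-2\sum_{k(x)>0\ {\rm odd}}\frac{k(x)+1}2\,W^{(\ell)}(x).
\end{equation}

The points of the two divisors defining $\ba_n$ are canonical lifts, defined over $\mathcal W=W(\overline\F_\ell)$. By [GZ2, III.6], the intersection number of two such points is $\frac12\sum_{k\geq1}\#\operatorname{Isom}_{\mathcal W/\ell^k}$. An isomorphism modulo $\ell$, together with the isogenies defining the Hecke operators, transports the two endomorphisms $s$ to elements $s_1,s_2\in\End(A)\otimes\Q$, for a supersingular curve $A/\overline\F_\ell$. They do not commute. So they identify $\End(A)\otimes\Q$ with $B_x$, for some $x$ such that $\ell$ is the only finite prime ramified in $B_x$. In particular $\ord_\ell m$ is odd and positive.

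The element $s_3/2$ acts by zero on the Lie algebra of $A$, and $\theta_2$ acts by $(\delta_2-r_2)/2$. The condition that $\theta_1$ acts by $(\delta_1-r_1)/2$ is then
\[
0\equiv\frac{x\delta_2/D_2-\delta_1}2=\frac{\delta_2}{D_2}\cdot\frac{x+\sqrt D}2 ,
\]
that is, $k(x)>0$. The isomorphism lifts to $\mathcal W/\ell^k$ exactly when $\theta_1$ lifts to the canonical lift for $\theta_2$ modulo $\ell^k$. By Gross [G], the endomorphisms of the formal group that lift are those in $\Z_\ell[\theta_2]+\ell^{k-1}(\End(A)\otimes\Z_\ell)$. So the condition is $\ord_\ell m\geq2(k-1)$, and the multiplicity is $(k(x)+1)/2$.

Conversely, fix such an $x$. By the Skolem-Noether theorem, the triples $(A,s_1,s_2)$ with the prescribed action on the Lie algebra form a single class under isogenies of degree prime to $\ell$. Only scalars commute with both $s_1$ and $s_2$. So the triples correspond bijectively, through their Tate modules, to the families of vertices at the primes $\ell'\neq\ell$. By Deuring's lifting theorem, and because of the factors $1/\#(\operatorname{Aut}/\pm1)$ in $Z_j$, each triple is counted once for each choice of level structure and of Hecke isogenies. At $p$, the operator $U_p^n$ gives the paths of length $n$ that start on the apartment $\mathcal V_2$ and do not set out towards a given end of it. These reach each vertex within distance $n$ of $\mathcal V_2$ exactly once. All the Hecke isogenies have degrees $d$ with $\chi_3(d)=1$, so the product of the two weights $\chi_3(s)$ is the product of the local symbols on the Tate modules of $A$.

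The weighted count is therefore $\prod_{\ell'\ne\ell}W'_{\ell'}(x)$. By Lemma \ref{match} this equals $W^{(\ell)}(x)$, and it vanishes if $B_x$ is ramified at a prime other than $\ell$. Hence
\[
\ord_{\mathfrak l}\ba_n=\sum_{k(x)>0\ {\rm odd}}\frac{k(x)+1}2\,W^{(\ell)}(x).
\]
Comparison with \eqref{valb} finishes the proof.
\end{proof}

\section{Completion of proofs}

We have not computed the valuations of $\ba_n^2\bb_n$ at $S$, and valuations would in any case not detect a power of the fundamental unit of $K$. The operators $T_q-2$ were inserted to deal with both points.

\begin{proposition}\label{cong}
Let $q\in\mathcal Q$, and let $\mathfrak q$ be a prime of $K$ above $q$. Then $\ba_n\equiv1$ and $\bb_n^4\equiv1$ modulo $\mathfrak q$.
\end{proposition}
\begin{proof}
The prime $q$ splits completely in $K'$. We saw in the proof of Proposition \ref{unit} that $\ba_n$ and $\bb_n$ are units at $\mathfrak q$.

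Write $\ba_n=u((T_q-2)Z)$. The divisor $Z$ is integral of degree zero, and it is rational over $K'\subset\Q_q$. Its reduction $\overline Z$ is disjoint from the reduction of the divisor of $u$, for the same reason as before. By the Eichler-Shimura relation, $(T_q-2)Z$ reduces to $(q-1)\overline Z$. Scale $u$ so that it has a non-zero reduction $\overline u$. Then $\ba_n\equiv\overline u(\overline Z)^{q-1}=1$.

For $\bb_n$, note that $T_q-2$ takes the characteristic function of an apartment to that of the set of vertices at distance one from it. So on the support of $\ee$ we have $\ord_q\rho=-1$. On the support of $\cc$, the lattice $\Lambda_\tau\otimes\Z_q$ has multiplier ring $\mathcal O'=\Z_q+q(\mathcal O_K\otimes\Z_q)$. Let
\[
\lambda:\Q_q^\times\to\F_q^\times/\pm1
\]
send $z$ to the residue of $zq^{-\ord_qz}$. We write its target additively. For $\alpha=(\alpha_1,\alpha_2)$ in $(K\otimes\Q_q)^\times=\Q_q^\times\times\Q_q^\times$, put $\lambda^\pm(\alpha)=\lambda(\alpha_1)\pm\lambda(\alpha_2)$. It suffices to show that $\lambda^+(\bb_n)=\lambda^-(\bb_n)=0$.

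The homomorphism $\lambda^+$ factors through the norm, so it kills the units of $K$. By \eqref{lambda} and \eqref{alpha}, and since $\beta=a\rho$,
\[
\lambda^+(\bb_n)=[\lambda(a/a_0)]=[\lambda(\beta)]-[\lambda(\rho)]-[\lambda(a_0)].
\]
As $\ord_q\rho=-1$, the value $\lambda(\rho)$ depends only on $\rho$ modulo $\Z$, and $\lambda(\beta)$ depends only on $v_q$. The first term vanishes by Corollary \ref{van2}, and the other two by \eqref{van1}.

The homomorphism $\lambda^-$ kills $\Q_q^\times$ and $\mathcal O'^\times$. In particular it kills $\epsilon_\tau$ when $\cc(\tau)\neq0$. For such $\tau$ write $\Lambda_\tau\otimes\Z_q=y_\tau\mathcal O'$. Then $\lambda^-(y_\tau)$ is well defined, and it depends only on $x$ and $v_q$. By \eqref{lambda} and \eqref{alpha},
\[
\lambda^-(\bb_n)=[\lambda^-(y_{\tau_0})]-[\lambda^-(y_\tau)].
\]
The two terms vanish by \eqref{van1} and Corollary \ref{van2} respectively.
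\end{proof}

Let $\mathcal U$ be the group of $S$-units of $K$.

\begin{lemma}\label{kummer}
There is a constant $\nu_0$ with the following property. For every large integer $\nu$, the set $\mathcal Q$ can be chosen so that:
\begin{enumerate}
\item[(a)] $\ord_p\prod_{q\in\mathcal Q}(a_q-2)\leq\nu_0$;
\item[(b)] if $\alpha\in\mathcal U$ is congruent to $1$ modulo all primes above $\mathcal Q$, then $\ord_p\log\alpha\geq\nu-\nu_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $K'_\infty=K'(\mu_{p^\infty})$ and $\mathcal M=K'_\infty(\mathcal U^{1/p^\infty})$. Choose $\sigma_1,\dots,\sigma_k\in\Gal(\overline\Q/K'_\infty)$ whose images generate $\Gal(\mathcal M/K'_\infty)$ topologically. Evaluating Kummer classes at these elements gives a $\Z_p$-linear map
\begin{equation}\label{kummermap}
\mathcal U\otimes\Z_p\longrightarrow\Z_p(1)^k .
\end{equation}
Its kernel is finite, since $\mathcal U\otimes\Z_p$ injects into $H^1(K',\Z_p(1))$ and $H^1(K'_\infty/K',\Z_p(1))$ is finite.

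The extension $\mathcal M/\Q$ is metabelian, and $E$ has no complex multiplication. By Serre's open image theorem [S], the image of $\Gal(\overline\Q/\mathcal M)$ acting on the $p$-adic Tate module of $E$ is an open subgroup of $\mathrm{SL}_2(\Z_p)$. The trace is not constant on any coset of such a subgroup. So we may modify each $\sigma_j$, without changing \eqref{kummermap}, so that its trace is different from $2$. These choices are now fixed.

Given $\nu$, choose by Chebotarev's theorem distinct odd primes $q_1,\dots,q_k$, outside $S$ and not occurring in $t$, such that $\sigma_j$ is a Frobenius element at $q_j$ in $K'(E[p^\nu],\mathcal U^{1/p^\nu})$. They split completely in $K'$, so $\mathcal Q=\{q_1,\dots,q_k\}$ is allowed. Since $a_{q_j}\equiv\operatorname{tr}\sigma_j\bmod p^\nu$, we get (a).

If $\alpha$ is as in (b), its $p^\nu$-th roots are fixed by every $\sigma_j$. So its image under \eqref{kummermap} is divisible by $p^\nu$. As that map has finite kernel, $\alpha$ is divisible by $p^{\nu-\nu_1}$ in $\mathcal U\otimes\Z_p$ modulo torsion, with $\nu_1$ independent of $\nu$. This gives (b).
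\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Put
\[
\mathcal E=2g\log_E\by-w\,\overline c_p\,\mathcal L(D_3)\log_EP .
\]
This number does not depend on $\mathcal Q$, and neither do $t$ and $S$. Given a large $\nu$, choose $\mathcal Q$ as in Lemma \ref{kummer}. By Propositions \ref{unit} and \ref{cong}, part (b) of the lemma applies to $(\ba_n^2\bb_n)^4$. Hence $\ord_p\log(\ba_n^2\bb_n)\geq\nu-\nu_0$ for every even $n$. By Propositions \ref{lima} and \ref{limb},
\[
\lim_{n\to\infty}\log(\ba_n^2\bb_n)=\frac{t(f)^2\prod_{q\in\mathcal Q}(a_q-2)^2}{\overline c_p\deg h}\cdot\mathcal E .
\]
By part (a), $\ord_p\mathcal E-\nu$ is bounded below independently of $\nu$. Therefore $\mathcal E=0$. This proves Theorem \ref{product}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
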